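\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\hk}[1]{|\!|\!| #1 |\!|\!|}

\title{The Boltzmann--Grad limit for Meyer substitution tilings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lorentz gas has a Boltzmann--Grad limit when the scatterers are attached to the tiles of any primitive non-periodic substitution tiling of $\R^d$ ($d\ge2$) with the Meyer property. Previous results applied only when the scatterers form a regular cut-and-project set, which forces pure point diffraction. We make no spectral assumption, and obtain the same limit for every tiling in the tiling space. The main step is to show, using renormalization and homogeneous dynamics, that the self-joinings of the tiling system seen along a typical trajectory are ergodic.
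\end{abstract}

\maketitle

\section{Introduction}

The \emph{Lorentz gas} associated with a uniformly discrete set $Y\subset\R^d$, $d \geq 2$, consists of a point particle which moves at unit speed and is reflected specularly by the balls of radius $r$ centered at the points of $Y$. If $Y$ has positive density, the typical distance between collisions is of order
$$R=r^{1-d}.$$
Fix a probability density $\rho$ on $\R^d\times S^{d-1}$, choose $(Q,v)$ according to $\rho$, and let $q(\cdot)$ be the trajectory starting at $RQ$ with velocity $v$. The probability of starting inside a scatterer tends to zero with $r$, and we ignore this event. We say that the \emph{Boltzmann--Grad limit} exists if the rescaled trajectory
\begin{equation}\label{eq: process}
Q_r(u)=R^{-1}q(Ru),\qquad u\ge0,
\end{equation}
converges in distribution in $C([0,\infty),\R^d)$ as $r\to0$.

When $Y$ is a Poisson process the limit exists and is governed by the linear Boltzmann equation \cite{Ga,Sp,BBS}. Marklof and Str\"ombergsson showed that a different limit exists when $Y$ is a lattice \cite{MS11}. They later treated regular cut-and-project sets, first for the free path length \cite{MS14} and then for the full trajectory \cite{MS24}. See \cite{PS} for finite unions of grids, and \cite{MV} for the free path length in a lattice with random defects.

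Besides the cut-and-project construction, the standard source of aperiodic order is substitution. Some substitution tilings, such as those of Penrose, give regular cut-and-project sets and are covered by \cite{MS24}. Many do not. The table, squiral, Thue--Morse and Rudin--Shapiro tilings have a continuous component in their spectrum (see \cite{Ro,BG}), and the sites they occupy are not described by a window with negligible boundary. Free paths and directions in such aperiodic sets have been the subject of numerical studies, see \cite{We,BGHJ}, but we know of no published limit theorem which applies to substitutions with mixed spectrum. In this paper we prove one for the whole class of substitutions with the Meyer property.

\subsection{Existence of the limit}
Let $X$ be the tiling space of a primitive substitution with prototiles $P_1,\dots,P_J$ and expansion map $\varphi$. We always assume that $X$ is non-periodic and has finite local complexity with respect to translations; the terminology is recalled in \S\ref{subsec: tilings}. The set of \emph{return vectors} is
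$$\Xi=\{z\in\R^d:\ \text{some } x\in X \text{ contains both a tile } P \text{ and } P+z\},$$
and $X$ has the \emph{Meyer property} if $\Xi-\Xi$ is uniformly discrete. This holds whenever $\Xi$ lies in a lattice. By \cite{LS}, it also holds whenever $\varphi$ is multiplication by a Pisot number, or by a complex Pisot number in the plane.

Choose arbitrary finite sets $D_1,\dots,D_J\subset\R^d$, not all empty, and for $x\in X$ put
\begin{equation}\label{eq: scatterers}
Y(x)=\bigcup_{a=1}^J\big(\Lambda_a(x)+D_a\big),\qquad \Lambda_a(x)=\{y:P_a+y\in x\}.
\end{equation}
For instance, $Y(x)$ may be the vertex set of a polyhedral tiling, or the set of centers of the tiles of one color.

\begin{thm}\label{thm: main}
Suppose that $X$ has the Meyer property. Then for every $x\in X$ and every probability density $\rho$, the process \eqref{eq: process} associated with $Y(x)$ converges in distribution as $r\to0$. The limit does not depend on $x$. Its paths are almost surely piecewise linear, with unit speed and finitely many corners in each bounded time interval.
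\end{thm}

Our argument gives no rate of convergence and uses the average over the initial position. It does not apply to substitutions without the Meyer property, for which we leave the question open.

\subsection{Free path lengths}
The proof expresses the limit as an integral over a homogeneous space, and in examples this can be made explicit. Consider the $d$-dimensional Thue--Morse substitution. It replaces a unit cube of color $c\in\Z/2\Z$ by $2^d$ unit cubes, the one at $\epsilon\in\{0,1\}^d$ having color $c+\epsilon_1+\dots+\epsilon_d$. Let $\BB$ denote the open unit ball in $\R^{d-1}$.

\begin{cor}\label{cor: free path}
In the setting of Theorem \ref{thm: main}, for every $T>0$ the probability that the first collision occurs before time $RT$ converges as $r\to0$, to a limit independent of $x$ and $\rho$. If $Y(x)$ consists of the centers of the cubes of color $1$ in a Thue--Morse tiling, the limit equals
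\begin{equation}\label{eq: TM}
\frac12\int_0^T\!\!\int_{\BB}\int 2^{-\#\left(\mathcal L\,\cap\,((-\xi,0)\times(w+\BB))\right)}\,d\mathcal L\,dw\,d\xi,
\end{equation}
where $d\mathcal L$ is the invariant probability measure on the space of unimodular lattices in $\R^d$.
\end{cor}

Thus the deterministic Thue--Morse set has the same free path law as a lattice whose points are deleted by independent fair coins.

\subsection{Ergodicity of fiber products}
A trajectory of length $O(R)$ passes near boundedly many \emph{potential} scatterers, which lie in a cut-and-project set and are typically at distance of order $R$ from one another. We need the frequency with which a translate of these sites is occupied in a prescribed way. Unique ergodicity does not determine it, since the pattern is as large as the region over which it is translated.

Any limit of such frequencies is given by an invariant measure on a fiber product of copies of $X$ over its Kronecker factor. The fiber products which occur are parametrized by a homogeneous space, and we prove in Theorem \ref{thm: ae ergodic} that almost all of them are ergodic, and hence uniquely ergodic. To do so we apply the inverse substitution. This spreads the parameters out until the Host--Kra seminorms can be used, while a failure of ergodicity would survive the passage to the limit.

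The uniformity behind this argument has a precedent in the work of Byszewski, Konieczny and M\"ullner \cite{BKM} on Gowers norms of automatic sequences. Our patterns, however, form a sparse family, to which such norms do not directly apply. From homogeneous dynamics we use the framework of \cite{MS14}, and the description by R\"uhr, Smilansky and Weiss \cite{RSW} of the algebraic groups which arise in it.

\section{Basics}\label{sec: basics}

We write $e(u)=e^{2\pi i u}$, and denote the coordinates of $u\in\R^d=\R\times\R^{d-1}$ by $(u_1,u_\perp)$.

\subsection{Substitution tilings}\label{subsec: tilings}
A \emph{prototile} is a labelled compact set which is the closure of its interior. Given an expanding linear map $\varphi$, a \emph{substitution} $\omega$ assigns to each prototile $P_a$ a tiling of $\varphi P_a$ by translates of prototiles. It is \emph{primitive} if, for some $j$, every $\omega^j(P_a)$ contains tiles of all types. The space $X$ consists of the tilings all of whose finite patches occur, up to translation, in some $\omega^j(P_a)$. Two tilings are close if they agree on a large ball after a small translation.

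\emph{Finite local complexity} means that up to translation there are finitely many patches of any given diameter; then $X$ is compact. We write $T_vx=x-v$, and \emph{non-periodic} means that $T_vx\ne x$ for all $v\neq0$. We have $\omega T_v=T_{\varphi v}\,\omega$ and $\varphi\Xi\subset\Xi$. We use the following facts.

\begin{itemize}
\item[\textbf{(T1)}] The action on $X$ is minimal, every patch of a tiling in $X$ occurs with bounded gaps in every tiling in $X$, and there is a unique invariant probability measure $\mu$. Tile boundaries have Lebesgue measure zero. See \cite{So97,Pr}.
\item[\textbf{(T2)}] The map $\omega:X\to X$ is a homeomorphism \cite{So98}. By (T1) it preserves $\mu$.
\item[\textbf{(T3)}] Every eigenfunction of $(X,\mu,\R^d)$ agrees a.e.\ with a continuous one \cite{So07}.
\end{itemize}

\subsection{The cut-and-project scheme}\label{subsec: scheme}
From now on $X$ has the Meyer property. By \cite[Thm.~3.1]{La}, the group $M_0$ generated by $\Xi$ is finitely generated, and there is a linear map $s:\R^d\to M_0\otimes\R$ such that $z\otimes1-s(z)$ is bounded for $z\in\Xi$.

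By (T1) and finite local complexity there is a finite set $E$ such that $Y(x)-Y(x)\subset\Xi+E$ for all $x$. Let $M$ be the group generated by $\Xi\cup E$. Identify $M\subset M\otimes\R$ with $\Z^N\subset\R^N$, and let $p:\R^N\to\R^d$ be the linear extension of the inclusion $M\subset\R^d$. In particular $p$ is injective on $\Z^N$.

A linear map which is bounded on $\Xi$ is zero, so $p\circ s=\mathrm{Id}$. Therefore
$$\R^N=V\oplus\ker p,\qquad V=s(\R^d).$$
For $m\in\R^N$ let $m^*=m-s(p(m))$ be its component in $\ker p$, and set
$$\Delta_C=\{p(m):m\in\Z^N,\ \|m^*\|\le C\}.$$
These sets are locally finite and satisfy $\Delta_C\pm\Delta_{C'}\subset\Delta_{C+C'}$, so they are uniformly discrete. Fix $C_0$ such that
\begin{equation}\label{eq: C0}
\Xi+\Xi\subset\Delta_{C_0},\qquad Y(x)-Y(x)\subset\Delta_{C_0}\quad(x\in X).
\end{equation}

\subsection{Homogeneous dynamics}\label{subsec: homogeneous}
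Let $F=\SL_d(\R)$ act on $V$ through $s$, and trivially on $\ker p$. Thus $p(gm)=g\,p(m)$ and $(gm)^*=m^*$ for $g\in F$. Let $\mathbf H$ be the smallest algebraic $\Q$-subgroup of $\SL_N$ containing $F$, and put $H=\mathbf H(\R)^\circ$ and $\Gamma=H\cap\SL_N(\Z)$. Let
$$a_r=\mathrm{diag}(r^{d-1},r^{-1},\dots,r^{-1})\in F,$$
and normalize the Haar measure $d\kappa$ on $\SO(d)$ so that its image under $\kappa\mapsto\kappa^{-1}e_1$ is the surface measure on $S^{d-1}$.

The next statement combines Ratner's orbit closure theorem \cite{Ra} with results of Shah \cite{Sh91,Sh96}; see \cite[Thm.~4.1]{MS14} for this formulation of the spherical averages.

\begin{thm}[Ratner, Shah]\label{thm: Shah}
The group $\Gamma$ is a lattice in $H$. If $\Gamma'\subset\Gamma$ has finite index, $f\in C_c(H/\Gamma')$ and $\eta\in C(\SO(d))$, then
$$\lim_{r\to0}\int\eta(\kappa)f(a_r\kappa\Gamma')\,d\kappa=\int\eta\,d\kappa\int_{H/\Gamma'}f,$$
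where the last integral is with respect to the invariant probability measure.
\end{thm}

Normalize the Haar measure $dg$ on $H$ so that $\Gamma$ has covolume one. Let $\bar\Gamma$ be the closure of $\Gamma$ in $\SL_N(\widehat\Z)$, with Haar probability measure $d\gamma$. Define measures on $\SO(d)\times H\times\bar\Gamma$ by
$$\nu_r=\int\sum_{\gamma\in\Gamma}\delta_{(\kappa,\,a_r\kappa\gamma,\,\gamma)}\,d\kappa.$$
Apply Theorem \ref{thm: Shah} to a principal congruence subgroup $\Gamma'$ and to the function $g\mapsto\sum_{\gamma\in\gamma_0\Gamma'}\psi(g\gamma)$, with $\psi\in C_c(H)$. This gives
\begin{equation}\label{eq: vague}
\nu_r\to d\kappa\,dg\,d\gamma\quad\text{vaguely, as } r\to0.
\end{equation}

\begin{thm}[{\cite[Lemma 3.2]{RSW}}]\label{thm: RSW}
Let $\SL_d(\R)$ act on $\R^N$ by the sum of its standard representation and a trivial representation, and suppose that no nonzero proper rational subspace is invariant. Then the smallest $\Q$-group containing it is $\Q$-isomorphic to $\mathrm{Res}_{\mathbb K/\Q}\SL_k$ or to $\mathrm{Res}_{\mathbb K/\Q}\mathrm{Sp}_{2k}$, for some $k$ and some number field $\mathbb K$.
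\end{thm}

\begin{cor}\label{cor: unipotents}
There are unipotent elements $u_1,\dots,u_D\in\Gamma$ such that the polynomial map $u(y)=u_1^{y_1}\cdots u_D^{y_D}$ from $\R^D$ to $H$ has Zariski dense image.
\end{cor}

\begin{proof}
Let $W$ be the smallest rational subspace containing $V$. A nonzero $F$-invariant rational subspace contains some $m\in\Z^N$ with $p(m)\ne0$. It then contains the vectors $(g-1)m$, $g\in F$, which span $V$, and so it contains $W$. Hence Theorem \ref{thm: RSW} applies to the action on $W$, and the restriction of $\mathbf H$ to $W$ is generated by unipotent $\Q$-subgroups.

The group $F$ acts trivially on $\R^N/W$, hence so does $\mathbf H$, and the kernel of the restriction to $W$ is unipotent. It follows that $\mathbf H$ is generated by one-parameter unipotent $\Q$-subgroups. By \cite[Prop.~2.2]{Bo} it is a product of finitely many of them, and each contains a nontrivial element of $\Gamma$.
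\end{proof}

\subsection{Host--Kra seminorms}\label{subsec: HK}
Let $T$ be an ergodic invertible transformation. For bounded real $f$, define $\hk{f}_1=|\int f|$ and
$$\hk{f}_{k+1}^{2^{k+1}}=\lim_{L\to\infty}\frac1L\sum_{j=1}^{L}\hk{f\cdot T^jf}_k^{2^k}.$$
Host and Kra \cite{HK} constructed an increasing sequence of factors $Z_k$ such that $\hk{f}_{k+1}=0$ if and only if $\mathbb E(f|Z_k)=0$. The factor $Z_0$ is trivial and $Z_1$ is the Kronecker factor. For $k\ge1$, $Z_{k+1}$ is an extension of $Z_k$ by a compact \emph{connected} abelian group \cite[Thm.~9.5]{HK}.

\section{Correlations and the Kronecker factor}\label{sec: Kronecker}

Let $\EE$ be the countable group of eigenvalues of $(X,\mu)$, regarded as linear functionals on $\R^d$. Let $Z$ be its compact dual, and define $\iota:\R^d\to Z$ by $\langle\alpha,\iota(v)\rangle=e(\alpha(v))$. By (T3) the Kronecker factor is given by a continuous map $\pi:X\to Z$ with $\pi(T_vx)=\pi(x)+\iota(v)$.

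By (T2), $\alpha\mapsto\alpha\circ\varphi$ is an automorphism of $\EE$. Let $\Phi$ be the dual automorphism of $Z$. The map $\pi\circ\omega-\Phi\circ\pi$ is continuous and translation invariant, and is therefore constant.

\subsection{Eigenvalues and fibers}
The next two lemmas are essentially known; compare \cite{So07,KS,BK}. In particular the finiteness of the fibers is due to Barge and Kellendonk \cite{BK}. We prove them in the form we need.

\begin{lem}\label{lem: eigenvalues}
\begin{itemize}
\item[(a)] If $\ell\in\mathrm{Hom}(M_0,\Z)$, then $\ell\circ s\in\EE$.
\item[(b)] Every $\alpha\in\EE$ equals $\ell\circ s$ for some rational linear functional $\ell$ on $\R^N$.
\end{itemize}
\end{lem}

\begin{proof}
For (a), let $\alpha=\ell\circ s$. The functional $\beta=\ell-\alpha\circ p$ is bounded on $\Xi$. For $y\in\Lambda_1(x)$ put
$$f(x)=e\Big(\sup_{y'\in\Lambda_1(x)}\beta(y'-y)-\alpha(y)\Big).$$
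Replacing $y$ by $y''\in\Lambda_1(x)$ changes the argument by the integer $-\ell(y''-y)$. So $f$ is a well-defined Borel function, and $f(T_vx)=e(\alpha(v))f(x)$.

For (b), let $z\in\Xi$. There is $x\in X$ such that $x$ and $T_zx$ have a common tile containing the origin in its interior. Then $\omega^jx$ and $T_{\varphi^jz}\,\omega^jx$ agree on balls whose radii tend to infinity, so (T3) gives $e(\alpha(\varphi^jz))\to1$.

Let $A$ be the invertible map of $M_0\otimes\R$ induced by $\varphi:M_0\to M_0$. The map $As-s\varphi$ is bounded on $\Xi$, so $As=s\varphi$. By the preceding paragraph, $\alpha pA^j=\ell_j+\varepsilon_j$ with $\ell_j$ integral and $\varepsilon_j\to0$. The integral functional $\ell_{j+1}-\ell_jA=\varepsilon_jA-\varepsilon_{j+1}$ therefore vanishes for all $j$ beyond some $j_0$. Put $\ell=\ell_{j_0}A^{-j_0}$. For $j\ge j_0$,
$$\alpha-\ell s=\varepsilon_jA^{-j}s=\varepsilon_js\varphi^{-j}\to0.$$
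So $\alpha=\ell s$, and we extend $\ell$ rationally to $\R^N$.
\end{proof}

Let $X_a=\{x\in X:P_a\in x\}$. By (T1), if $x,x'\in X_a$ then $x'$ is a limit of tilings $T_zx$ with $z\in\Xi$. Hence
\begin{equation}\label{eq: transversal}
\pi(X_a)-\pi(X_a)\subset\overline{\iota(\Xi)}.
\end{equation}

\begin{lem}\label{lem: fibers}
\begin{itemize}
\item[(a)] There is $\delta>0$ such that if $v\ne0$ and $\iota(v)\in\overline{\iota(\Xi+\Xi)}$, then $\|v\|\ge\delta$.
\item[(b)] The fibers of $\pi$ have bounded cardinality.
\end{itemize}
\end{lem}

\begin{proof}
Suppose $\iota(z_j)\to\iota(v)$ with $z_j\in\Xi+\Xi$. Passing to a subsequence, $z_j^*\to w$ with $\|w\|\le C_0$. For $\ell\in\mathrm{Hom}(M_0,\Z)$, Lemma \ref{lem: eigenvalues}(a) gives
$$e(\ell(s(v)))=\lim e(\ell(s(z_j)))=\lim e(-\ell(z_j^*))=e(-\ell(w)).$$
Thus $s(v)+w\in M_0$ and $v\in\Delta_{C_0}$. This proves (a).

If $\pi(x)=\pi(x')$, $y\in\Lambda_a(x)$ and $y'\in\Lambda_a(x')$, then by \eqref{eq: transversal} and (a), either $y=y'$ or $\|y-y'\|\ge\delta$. So the tilings in any one fiber display at most $N_0$ different patches on the unit ball, with $N_0$ independent of the fiber. Given finitely many distinct tilings in a fiber, their images under $\omega^{-j}$ lie in a common fiber, and for large $j$ they have distinct patches on the unit ball. Hence there are at most $N_0$ of them.
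\end{proof}

Write $\mu=\int_Z\mu_z\,dz$ for the disintegration over $\pi$. The function $x\mapsto\mu_{\pi(x)}(\{x\})$ is invariant. By Lemma \ref{lem: fibers}(b), there is therefore an integer $c\ge1$ such that a.e.\ $\mu_z$ is the uniform measure on $c$ points.

\subsection{Fiber products}
For $t=(t_1,\dots,t_k)\in Z^k$ define
\begin{gather*}
X_t=\{(x_1,\dots,x_k)\in X^k:\pi(x_1)-t_1=\dots=\pi(x_k)-t_k\},\\
\lambda_t=\int_Z\mu_{z+t_1}\otimes\dots\otimes\mu_{z+t_k}\,dz.
\end{gather*}
We call $t$ \emph{ergodic} if $\lambda_t$ is ergodic for the diagonal action of $\R^d$. The ergodic tuples form a Borel set, and a subtuple of an ergodic tuple is ergodic. Applying $\omega$ in each coordinate maps $\lambda_t$ to $\lambda_{\Phi t}$, and maps invariant sets to invariant sets.

\begin{lem}\label{lem: unique}
If $t$ is ergodic, then $\lambda_t$ is the only invariant probability measure on $X_t$.
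\end{lem}

\begin{proof}
Let $\lambda$ be such a measure. Its marginals are $\mu$, by (T1). Disintegrate it as $\int\lambda^z\,dz$ over $z=\pi(x_1)-t_1$. The marginals of $\lambda^z$ are the finitely supported measures $\mu_{z+t_i}$, so $\lambda^z$ is absolutely continuous with respect to their product. Thus $\lambda\ll\lambda_t$, and ergodicity gives $\lambda=\lambda_t$.
\end{proof}

In the following statement, no relation between $R_j$ and the size of $h^{(j)}$ is assumed.

\begin{prop}\label{prop: correlations}
For all $k$ and $C$ there is a bounded Borel function $\Psi$ on $Z^k$ with the following property. Suppose that $h^{(j)}\in\Delta_C^k$ and that $(\iota(h^{(j)}_i))_i$ converges to an ergodic tuple $t$. Let $x_j\in X$ and $R_j\to\infty$, and let $G_j\to G$ uniformly, where these are continuous functions on $\R^d$ supported in a common compact set. Then
\begin{equation}\label{eq: correlation}
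R_j^{-d}\sum_{y\in\R^d}G_j(y/R_j)\prod_{i=1}^k\one_{Y(x_j)}\big(y+h_i^{(j)}\big)\ \longrightarrow\ \Psi(t)\int G.
\end{equation}
\end{prop}

\begin{proof}
We may assume $G_j=G\ge0$ and $\int G=1$. Take a continuous $b\ge0$ with $\int b^k=1$, supported in a ball about the origin whose diameter is less than the length of any nonzero element of $\Delta_{C_0+2C}$. The function $f(x)=\sum_{y\in Y(x)}b(y)$ is continuous on $X$. By \eqref{eq: C0}, for $h\in\Delta_C^k$,
$$\prod_if(T_{u+h_i}x)=\sum_yb(y-u)^k\prod_i\one_{Y(x)}(y+h_i).$$
Hence, up to $o(1)$, the left-hand side of \eqref{eq: correlation} is the integral of $f^{\otimes k}$ with respect to the probability measure
$$\int\delta_{\big(T_{u+h_i^{(j)}}x_j\big)_i}\,R_j^{-d}G(u/R_j)\,du.$$
Every limit point of these measures is invariant and, since $\pi$ is continuous, is supported on $X_t$. By Lemma \ref{lem: unique} they converge to $\lambda_t$. So we may take
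\begin{equation}\label{eq: Psi}
\Psi(t)=\int f^{\otimes k}\,d\lambda_t=\int_Z\prod_{i=1}^k\mathbb E(f|Z)(z+t_i)\,dz. \qedhere
\end{equation}
\end{proof}

Expanding the product and passing to subtuples, we see that the limit in \eqref{eq: correlation} also exists when some, but not all, of the factors $\one_{Y(x_j)}$ are replaced by $1-\one_{Y(x_j)}$.

\section{Almost all fiber products are ergodic}\label{sec: ergodic}

For $(g,\gamma)\in H\times\bar\Gamma$ and $m\in\Z^N$, define $\theta(g,\gamma,m)\in Z$ by
\begin{equation}\label{eq: theta}
\langle\alpha,\theta(g,\gamma,m)\rangle=e\big(\ell(\gamma m)-\ell(gm)+\alpha(p(gm))\big),
\end{equation}
where $\ell$ is rational and $\alpha=\ell\circ s$, as in Lemma \ref{lem: eigenvalues}(b). The character $e(\ell(\cdot))$ of $\Z^N$ has finite order, so it makes sense on $\widehat\Z^N$. A rational functional vanishing on $V$ is fixed by $F$ and hence by $\mathbf H$. So \eqref{eq: theta} does not depend on the choice of $\ell$.

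The map $\theta$ is continuous. Since $\ell-\alpha\circ p$ is fixed by $F$, it satisfies
\begin{equation}\label{eq: theta on orbit}
\theta(g_0\gamma,\gamma,m)=\iota(p(\gamma m))\qquad(g_0\in F,\ \gamma\in\Gamma).
\end{equation}

\begin{thm}\label{thm: ae ergodic}
Let $\mathbf m_1,\dots,\mathbf m_k$ be distinct elements of $(\Z^N)^L$, and write $\mathbf m_i=(m_{i1},\dots,m_{iL})$. Then for Haar almost every $(g_l,\gamma_l)_{l}\in(H\times\bar\Gamma)^L$, the tuple
\begin{equation}\label{eq: tuple}
t=\Big(\sum_{l=1}^L\theta(g_l,\gamma_l,m_{il})\Big)_{i=1}^k
\end{equation}
is ergodic.
\end{thm}

The proof rests on three lemmas.

\begin{lem}\label{lem: renormalization}
Every ergodic tuple in $Z^k$ has a neighborhood $O$ such that, whenever $\Phi^{-j}t\in O$ for infinitely many $j\ge0$, the tuple $t$ is ergodic.
\end{lem}

\begin{lem}\label{lem: spread}
Let $b_1,\dots,b_k$ be distinct vectors in a finite-dimensional real vector space $U$. Let $\nu$ be a probability measure on $Z^k$ which, for every linear map $B:U\to\R^d$, is invariant under translation by $(\iota(Bb_i))_i$. Then $\nu$-a.e.\ tuple is ergodic.
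\end{lem}

\begin{lem}\label{lem: decay}
Let $\alpha_1,\dots,\alpha_k\in\EE$ and $m_1,\dots,m_k\in\Z^N$ satisfy $\sum_i\alpha_i\otimes p(m_i)\ne0$. Then for every $\psi\in L^1(H\times\bar\Gamma)$,
$$\lim_{j\to\infty}\int\psi(g,\gamma)\prod_{i=1}^k\big\langle\alpha_i,\Phi^{-j}\theta(g,\gamma,m_i)\big\rangle\,dg\,d\gamma=0.$$
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm: ae ergodic} assuming Lemmas \ref{lem: renormalization}--\ref{lem: decay}]
Suppose the theorem fails. Then some absolutely continuous probability measure on $(H\times\bar\Gamma)^L$ is mapped by \eqref{eq: tuple} to a measure $\nu'$ concentrated on non-ergodic tuples. Let $\nu$ be a limit point of $\Phi^{-j}_*\nu'$.

Approximate the density in $L^1$ by sums of product functions and apply Lemma \ref{lem: decay}. It follows that the Fourier coefficient of $\nu$ at $(\alpha_1,\dots,\alpha_k)$ vanishes unless $\sum_i\alpha_i\otimes p(m_{il})=0$ for every $l$. Put $b_i=(p(m_{il}))_l\in\R^{dL}$. These vectors are distinct, and the last condition says that $\sum_i\alpha_i(Bb_i)=0$ for all linear $B$. So $\nu$ satisfies the hypothesis of Lemma \ref{lem: spread}, and its support contains an ergodic tuple.

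Let $O$ be an open neighborhood of this tuple as in Lemma \ref{lem: renormalization}. Then
$$\limsup_{j\to\infty}\nu'(\{t:\Phi^{-j}t\in O\})\ge\nu(O)>0.$$
Hence the set of $t$ for which $\Phi^{-j}t\in O$ infinitely often has positive $\nu'$-measure. All such $t$ are ergodic, a contradiction.
\end{proof}

\subsection{Proof of Lemma \ref{lem: renormalization}}
We use overlaps of $k$ tiles, in the spirit of Solomyak's overlaps of two tiles \cite{So97}. Let $X^\circ$ be the set of tilings in which the origin is interior to a tile. It is open, and $\mu(X^\circ)=1$ by (T1). For $\mathbf x\in(X^\circ)^k$, let $P_{a_i}+y_i$ be the tile of $x_i$ at the origin, and define the \emph{overlap type}
$$\tau(\mathbf x)=(a_1,\dots,a_k;\ y_2-y_1,\dots,y_k-y_1).$$
This is a continuous map from $(X^\circ)^k$ to a compact metric space $\Theta$, a finite disjoint union of Euclidean balls.

If $\mathbf x\in X_t$, then
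$$\iota(y_i-y_1)+t_i-t_1=\pi(T_{y_i}x_i)-\pi(T_{y_1}x_1)\in\pi(X_{a_i})-\pi(X_{a_1}).$$
By \eqref{eq: transversal} and Lemma \ref{lem: fibers}(a), the values of $\tau$ on $X_t$ form a $\delta'$-separated subset of $\Theta$, where $\delta'>0$ does not depend on $t$. So any function from this subset to $[0,1]$ extends to a $(1/\delta')$-Lipschitz function $\Theta\to[0,1]$. Let $\mathcal U$ be the family of all such Lipschitz functions; it is compact in the uniform norm.

\medskip
\noindent\textbf{Step 1: Invariant sets become functions of the overlap type.}
Let $\Omega\subset X_t$ be an invariant Borel set, and put $\Omega_j=\omega^{-j}\Omega$ and $\lambda^{(j)}=\lambda_{\Phi^{-j}t}$. We claim that
\begin{equation}\label{eq: local}
\inf_{u\in\mathcal U}\ \|\one_{\Omega_j}-u\circ\tau\|_{L^1(\lambda^{(j)})}\to0\qquad(j\to\infty).
\end{equation}

Given $\varepsilon>0$, choose a ball $K$ about the origin, and a set $\Omega'$ depending only on the tiles which meet $K$, such that $\lambda_t(\Omega\triangle\Omega')<\varepsilon$. Membership in $\omega^{-j}\Omega'$ depends only on the tiles meeting $\varphi^{-j}K$. The marginals of $\lambda^{(j)}$ are $\mu$. So for large $j$, outside a set of $\lambda^{(j)}$-measure $\varepsilon$, the set $\varphi^{-j}K$ is interior to a single tile in each coordinate.

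Thus $\one_{\Omega_j}$ is within $2\varepsilon$ in $L^1$ of a function of $(\tau,y_1)$, and hence within $4\varepsilon$ of $\mathbb E(\one_{\Omega_j}|\tau,y_1)$. Under any finite invariant measure, the positions at which a given overlap type occurs form a translation invariant point process, whose intensity is a multiple of Lebesgue measure. Applying this to $\lambda^{(j)}$ and to its restriction to $\Omega_j$ shows that $\mathbb E(\one_{\Omega_j}|\tau,y_1)$ depends only on $\tau$. This proves \eqref{eq: local}.

\medskip
\noindent\textbf{Step 2: Passing to the limit.}
If $t$ is not ergodic, there is an invariant set $\Omega$ with $0<\lambda_t(\Omega)<1$. Its conditional measure over $z\in Z$ is invariant, hence a.e.\ constant, and is a multiple of $c^{-k}$. So $c^{-k}\le\lambda_t(\Omega)\le1-c^{-k}$.

Suppose the lemma fails at an ergodic tuple $t_\infty$. By Step 1 there are tuples $t^{(n)}\to t_\infty$, invariant sets $\Omega^{(n)}\subset X_{t^{(n)}}$ with measure in $[c^{-k},1-c^{-k}]$, and $u_n\in\mathcal U$, such that
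$$\|\one_{\Omega^{(n)}}-u_n\circ\tau\|_{L^1(\lambda_{t^{(n)}})}\to0.$$
We may assume that $u_n\to u$ uniformly.

Consider the normalized restrictions of $\lambda_{t^{(n)}}$ to $\Omega^{(n)}$ and to its complement. Their limit points are invariant measures on $X_{t_\infty}$, so by Lemma \ref{lem: unique} both sequences converge to $\lambda_{t_\infty}$. The function $u\circ\tau$ is continuous $\lambda_{t_\infty}$-a.e. The first sequence therefore gives $\int u\circ\tau\,d\lambda_{t_\infty}=1$, and the second gives $\int u\circ\tau\,d\lambda_{t_\infty}=0$. This is a contradiction. \qed

\subsection{Proof of Lemma \ref{lem: spread}}
By \cite{PuS} we can choose $v\in\R^d$ such that $T=T_v$ is ergodic on $(X,\mu)$. Its eigenspaces are one-dimensional and preserved by $\R^d$, so its Kronecker factor is $Z$. Since $\pi$ has finite fibers, the connected groups in \S\ref{subsec: HK} are trivial. Consequently
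\begin{equation}\label{eq: uniform}
\mathbb E(f|Z)=0\quad\Longrightarrow\quad\hk{f}_k=0\ \text{ for all } k.
\end{equation}

Put $\lambda=\int\lambda_t\,d\nu(t)$. It is invariant under the diagonal action and under all the maps $T_{Bb_1}\times\dots\times T_{Bb_k}$. For $i<k$ choose $B_i$ with $B_i(b_k-b_i)=v$, and let
$$S_i=T_{B_i(b_1-b_i)}\times\dots\times T_{B_i(b_k-b_i)},\qquad S_k=T\times\dots\times T.$$
These maps commute and preserve $\lambda$. Each acts as $T$ on the last coordinate, and for $i<k$ the map $S_i$ fixes the $i$-th coordinate.

We claim that if $f,\phi_1,\dots,\phi_l$ are real and bounded by one, $l \le k$, and $\phi_i$ is $S_i$-invariant, then
\begin{equation}\label{eq: CS}
\Big|\int f(x_k)\,\phi_1\cdots\phi_l\,d\lambda\Big|\le\hk{f}_l.
\end{equation}
For $l=1$ this follows from the mean ergodic theorem for $S_1$. For $l>1$, by the mean ergodic theorem for $S_l$ and the Cauchy--Schwarz inequality, the square of the left-hand side is at most
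$$\lim_{n\to\infty}\frac1n\sum_{j=1}^n\int(f\cdot T^jf)(x_k)\prod_{i<l}\big(\phi_i\cdot S_l^j\phi_i\big)\,d\lambda.$$
By induction and H\"older's inequality, this is at most $\hk{f}_l^2$.

Now let $f_1,\dots,f_k$ be real functions on $X$ bounded by one, and let $\phi$ be the limit of the ergodic averages of $f_1\otimes\dots\otimes f_k$ under the diagonal action. Suppose $\mathbb E(f_k|Z)=0$. Apply \eqref{eq: CS} with $l=k$, $\phi_i=f_i(x_i)$ for $i<k$, and $\phi_k=\phi$. By \eqref{eq: uniform} we get $\int\phi^2\,d\lambda=0$. The same holds with any other index in place of $k$.

In general, then, replacing each $f_i$ by $\mathbb E(f_i|Z)$ changes $\phi$ only on a $\lambda$-null set. After this replacement the tensor product is, on $X_t$, a function of $z=\pi(x_1)-t_1$, and the action on $Z$ is ergodic. So $\phi$ is $\lambda_t$-a.e.\ constant for $\nu$-a.e.\ $t$. Letting the $f_i$ run over a countable dense family of continuous functions completes the proof. \qed

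\subsection{Proof of Lemma \ref{lem: decay}}
Let $\FF$ be the finite-dimensional $\Q$-vector space of functions on $H$ which are rational affine combinations of matrix entries, taken modulo constants. Those with integer coefficients form a lattice $\FF_\Z$, which is invariant under left translation by $\Gamma$. For $f\in\FF$ let $\mathrm{den}(f)$ be the least $q\ge1$ with $qf\in\FF_\Z$, and fix a norm on $\FF\otimes\R$.

Choose rational $\ell_{ij}$ with $\ell_{ij}\circ s=\alpha_i\circ\varphi^{-j}$, and put $f_j(g)=\sum_i\ell_{ij}(gm_i)$. Since $\varphi^{-j}\to0$, formula \eqref{eq: theta} shows that the integral in the lemma equals
\begin{equation}\label{eq: oscillatory}
\int\psi(g,\gamma)\,e\big(f_j(\gamma)-f_j(g)\big)\,dg\,d\gamma+o(1).
\end{equation}

For $g\in F$ we have $(g-1)m_i\in V$, so
$$f_j(g)-f_j(1)=\sum_i\alpha_i\big(\varphi^{-j}(g-1)p(m_i)\big).$$
This tends to zero pointwise on $F$. On the other hand, it is not identically zero for any $j$, because the matrices $g-1$ span all $d\times d$ matrices and $\sum\alpha_i\otimes p(m_i)\ne0$. So the sequence $(f_j)$ takes each value in $\FF$ only finitely often, and
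$$\|f_j\|+\mathrm{den}(f_j)\to\infty.$$

By approximation in $L^1$, we may assume that $\psi$ is the product of a function $\psi_0\in C_c(H)$ and the indicator of a coset $\Sigma$ of an open subgroup of $\bar\Gamma$. Then the integral in \eqref{eq: oscillatory} is a product of two bounded factors. It suffices to show that the factor over $H$ tends to zero if $\|f_j\|\to\infty$, and that the factor over $\Sigma$ tends to zero if $\mathrm{den}(f_j)\to\infty$.

We use the map $u$ of Corollary \ref{cor: unipotents}. By Zariski density, the $\Q$-linear map sending $f\in\FF$ to the nonconstant coefficients of the polynomial $f(u(y))$ is injective. We also use two classical facts about polynomials $P$ of bounded degree in $D$ variables; see \cite[Chaps.~1--2]{ACK}.
\begin{itemize}
\item The integral of $e(P)$ over a fixed cube tends to zero as the largest nonconstant coefficient of $P$ tends to infinity in absolute value.
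\item If $P$ is rational, the mean of $e(P)$ over $\Z^D$ tends to zero as the least common denominator of its nonconstant coefficients tends to infinity.
\end{itemize}

Suppose $\|f_j\|\to\infty$. Up to an error which tends to zero with $\eta$, uniformly in $j$, the factor over $H$ equals
$$\int_H\psi_0(g)\ \eta^{-D}\!\int_{[0,\eta]^D}e\big(-f_j(gu(y))\big)\,dy\,dg.$$
Left translation by $g$ is an invertible map of $\FF\otimes\R$. So by the first fact, the inner integral tends to zero for each $g$ and $\eta$.

Suppose $\mathrm{den}(f_j)\to\infty$. Fix $q\ge1$ such that $\Sigma u(qy)=\Sigma$ for all $y\in\Z^D$. The factor over $\Sigma$ is unchanged if $e(f_j(\gamma))$ is replaced by the mean of $e(f_j(\gamma u(qy)))$ over $y\in\Z^D$. Left translation by $\gamma\in\Gamma$ preserves denominators. So by the second fact, this mean tends to zero uniformly for $\gamma\in\Gamma$, and by continuity uniformly on $\bar\Gamma$. \qed

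\section{From correlations to the Boltzmann--Grad limit}\label{sec: limit}

We now prove Theorem \ref{thm: main} and Corollary \ref{cor: free path}. Fix $x\in X$ and $T>0$, and write $Y=Y(x)$. By approximation in total variation we may assume that $\rho$ is continuous and compactly supported. Times are measured in units of $R$.

\subsection{Two facts about billiard paths}
If a reflection changes the velocity from $v$ to $v'\ne v$, the outer normal at the point of collision is $\nn(v,v')=(v'-v)/\|v'-v\|$. Its projection $w(v,v')$ to $v^\perp$ is the impact parameter. The map $v'\mapsto w(v,v')$ is a diffeomorphism from $S^{d-1}\smallsetminus\{v\}$ onto the open unit ball of $v^\perp$. Its Jacobian $\sigma(v,v')$ is the differential cross section, and depends only on $\|v-v'\|$.

Consider a path with successive velocities $v_0,\dots,v_n$ which is reflected by the balls at $y_1,\dots,y_n$, all other balls being ignored. Put $h_i=y_{i+1}-y_i$, $\hat h_i=h_i/\|h_i\|$ and $\nn_i=\nn(v_{i-1},v_i)$. Such paths are exactly the solutions of
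\begin{equation}\label{eq: path}
v_i=\frac{h_i+r(\nn_{i+1}-\nn_i)}{\|h_i+r(\nn_{i+1}-\nn_i)\|}\qquad(0<i<n).
\end{equation}
The following is a standard computation in geometric optics; compare \cite{MS11,MS24}.

\begin{lem}\label{lem: Jacobian}
Fix $n$ and $\varepsilon>0$. Suppose that $\|h_i\|\ge\varepsilon R$ for all $i$, and that consecutive terms of $v_0,\hat h_1,\dots,\hat h_{n-1},v_n$ are at distance at least $\varepsilon$. For small $r$, the system \eqref{eq: path} has a unique solution with the given $v_0$ and $v_n$, and $v_i=\hat h_i+O(r^d)$. For fixed $v_0$, the map $v_n\mapsto v_1$ is smooth and injective, with Jacobian
$$\big(1+O(r^d)\big)\prod_{i=1}^{n-1}\Big(\frac r{\|h_i\|}\Big)^{d-1}\sigma(v_i,v_{i+1}).$$
\end{lem}

\begin{proof}
We have $r/\|h_i\|=O(r^d)$. So the right-hand side of \eqref{eq: path} is $\hat h_i+O(r^d)$, and defines a contraction near $(\hat h_i)_i$. This gives existence, uniqueness and smoothness. Injectivity holds because $v_0$, $v_1$ and the $y_i$ determine the path.

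Now differentiate \eqref{eq: path} with $\delta v_0=0$. Let $W_i$ be the derivative of $w(v_i,\cdot)$ at $v_{i+1}$; it is bounded and has a bounded inverse. We obtain
$$\delta v_i=\frac r{\|h_i\|}\Big(\big(W_i+O(r^d)\big)\delta v_{i+1}+O\big(\|\delta v_i\|+\|\delta v_{i-1}\|\big)\Big).$$
By induction on $i$, this gives $\delta v_i=\frac r{\|h_i\|}(W_i+O(r^d))\,\delta v_{i+1}$. Taking determinants finishes the proof.
\end{proof}

The second fact is a consequence of the invariance of Liouville measure. At all times in $[0,T]$, the state of the particle has density $O(R^{-d})$ and its position is $O(R)$. Let $I\subset[0,T]$ be an interval and let $A_y\subset S^{d-1}\times S^{d-1}$, $y\in Y$, be Borel sets. Consider the collisions at times in $I$ whose incoming and outgoing velocities belong to $A_y$, where $y$ is the scatterer hit. Summing the flux through the $O(R^d)$ scatterers within reach, we find that their expected number is
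\begin{equation}\label{eq: flux}
O\Big(|I|\ \sup_y\int_{A_y}\sigma(v,v')\,dv\,dv'\Big).
\end{equation}

\begin{lem}\label{lem: tight}
Outside an event whose probability tends to zero with $\varepsilon$, uniformly for small $r$, the following hold. There are at most $1/\varepsilon$ collisions in $[0,T]$, they divide $[0,T]$ into intervals of length at least $\varepsilon$, and each changes the velocity by at least $\varepsilon$.
\end{lem}

\begin{proof}
All assertions are immediate from \eqref{eq: flux}, except for the bound on the time between two collisions. The velocities with which a particle can leave the ball at $y$ and hit the ball at $y+h$ have measure $O((r/\|h\|)^{d-1})$. Since $Y$ is uniformly discrete, the sum of this over nonzero $h\in Y-y$ with $\|h\|\le2\varepsilon R$ is $O(\varepsilon)$. So \eqref{eq: flux} applies here too.
\end{proof}

\subsection{Proof of Theorem \ref{thm: main}}
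Fix $n\ge1$. For a trajectory with at least $n$ collisions, let $y_i$, $h_i$ and $v_i$ be as above. Let $\xi_0,\dots,\xi_{n-1}$ be the durations of its first $n$ legs, and put $\xi_n=T-\sum_{i<n}\xi_i$. Let
$$G=G(y_1/R,\ \xi_0,\dots,\xi_{n-1},\ v_0,\dots,v_n)$$
be continuous, with compact support in the region where $\xi_0,\dots,\xi_n>0$ and $v_i\neq v_{i-1}$ for all $i$. We will show that
\begin{align*}
I_r&=\mathbb E\big[G;\ \text{exactly } n \text{ collisions in }[0,T]\big],\\
I'_r&=\mathbb E\big[G;\ \text{at least } n \text{ collisions in }[0,T]\big]
\end{align*}
converge as $r\to0$, to limits independent of $x$.

This implies the theorem. Indeed, when there are exactly $n$ collisions, $Q_r|_{[0,T]}$ is, up to $O(r^d)$, a continuous function of the arguments of $G$. The case of no collision is reduced to $I_r'$ with $n=1$ by taking complements. So by Lemma \ref{lem: tight}, the expectation of every bounded continuous function of $Q_r|_{[0,T]}$ converges. The paths are $1$-Lipschitz, so their laws are tight. The description of the limiting paths also follows from Lemma \ref{lem: tight}.

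We treat $I_r$. For $I'_r$, one omits the condition on the last leg below.

\medskip
\noindent\textbf{Step 1: Attaching a rotation to each leg.}
Given the trajectory, choose $\kappa_0,\dots,\kappa_n\in\SO(d)$ independently, as follows. For $i=0$ and $i=n$, take $\kappa_i$ uniform among the rotations with $\kappa_iv_i=e_1$. For $0<i<n$, take $\kappa_i$ uniform in the set
$$\{\kappa:\ a_r\kappa h_i\in(0,\infty)\times\BB\}.$$
On the support of $G$, the Haar measure of this set is
\begin{equation}\label{eq: cap}
(1+o(1))\,\mathrm{vol}(\BB)\,(r/\|h_i\|)^{d-1},
\end{equation}
and its elements satisfy $\kappa^{-1}e_1=v_i+O(r^d)$.

On the support of $G$, each $v_i$ has a bounded density, by \eqref{eq: flux}. Since \eqref{eq: cap} is comparable to the measure of a cap of radius $r^d$, the same is true of each $\kappa_i$, uniformly in $r$.

Choose $\psi\ge0$ in $C_c(H)$ such that $\bar\psi(g)=\sum_{\gamma\in\Gamma}\psi(g\gamma)$ is at most one and $\int\psi\,dg>1-\varepsilon$. By Theorem \ref{thm: Shah}, inserting the factor $\prod_{i=0}^n\bar\psi(a_r\kappa_i)$ changes $I_r$ by $O(\varepsilon)+o(1)$. It therefore suffices to prove convergence of the modified expectation, which we denote by $I_r(\psi)$.

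\medskip
\noindent\textbf{Step 2: Summing over itineraries.}
The initial position is $y_1+r\nn_1-R\xi_0v_0$. Its volume element is
$$R\,d\xi_0\cdot r^{d-1}\sigma(v_0,v_1)\,dv_1=\sigma(v_0,v_1)\,d\xi_0\,dv_1,$$
and the initial density is $R^{-d}(\rho(y_1/R-\xi_0v_0,v_0)+o(1))$. Put
$$\widetilde G=G\cdot\rho(y_1/R-\xi_0v_0,v_0)\prod_{i=1}^n\sigma(v_{i-1},v_i).$$

Sum over $y=y_1$ and over $h_1,\dots,h_{n-1}\in\Delta_{C_0}$, and change variables from $v_1$ to $v_n$ by Lemma \ref{lem: Jacobian}. The powers of $r/\|h_i\|$ in the Jacobian cancel against those in the density of $\kappa_i$, given by \eqref{eq: cap}. Finally, expand each $\bar\psi(a_r\kappa_i)$ as a sum over $\gamma_i\in\Gamma$, and write $g_i=a_r\kappa_i\gamma_i$ and $h_i=p(\gamma_im_i)$. Then $a_r\kappa_ih_i=p(g_im_i)$, and we obtain
\begin{equation}\label{eq: main formula}
\begin{split}
I_r(\psi)=\mathrm{vol}(\BB)^{1-n}\sum_{m_1,\dots,m_{n-1}}\int_0^T\!\!\int
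&\Big(R^{-d}\sum_y\widetilde G\,\chi\Big)\prod_{0<i<n}\one_{(0,\infty)\times\BB}\big(p(g_im_i)\big)\\
&\times\prod_{i=0}^n\psi(g_i)\,d\nu_r(\kappa_i,g_i,\gamma_i)\ d\xi_0+o(1).
\end{split}
\end{equation}
Here $\widetilde G$ is evaluated on the solution of \eqref{eq: path}. The factor $\chi$ is the indicator of the event that $y_1,\dots,y_n\in Y$ and that none of the $n+1$ legs is obstructed by another scatterer.

We may restrict the $m_i$ to a finite set independent of $r$. Indeed, put $y_0=y_1$. Suppose that $y_i$ and $y_i+p(\gamma_im)$ belong to $Y$, and that the ball about the latter point meets the $i$-th leg. Then $p(g_im)$ is bounded, and $(g_im)^*=(\gamma_im)^*$ is bounded by \eqref{eq: C0}. Since $g_i\in\supp\psi$, the vector $m$ lies in a fixed finite set $M_\psi\subset\Z^N$. In particular $m_i\in M_\psi\smallsetminus\{0\}$. The integrand in \eqref{eq: main formula} is uniformly bounded, which justifies the error term.

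\medskip
\noindent\textbf{Step 3: Identifying the obstructing sites.}
Fix $m_1,\dots,m_{n-1}$. Let $r\to0$ along a sequence, and suppose that the variables $\xi_0$ and $(\kappa_i,g_i,\gamma_i)_i$ in \eqref{eq: main formula} converge; we use the same letters for their limits. In the limit, $v_i=\kappa_i^{-1}e_1$ for all $i$, and $\xi_i=p(g_im_i)_1$ for $0<i<n$. We may assume that these values lie in the region where $G$ is supported, since otherwise the integrand tends to zero.

Under the map $u\mapsto a_r\kappa_i(u-y_i)$, the $r$-neighborhood of the $i$-th leg converges to the cylinder
$$\mathcal C_i=[u_i^-,u_i^+]+\big(\{0\}\times\BB\big).$$
The ends of its axis are
\begin{align*}
u_0^+&=(0,(\kappa_0\nn_1)_\perp), & u_0^-&=u_0^+-\xi_0e_1,\\
u_i^-&=(0,(\kappa_i\nn_i)_\perp), & u_i^+&=p(g_im_i)+(0,(\kappa_i\nn_{i+1})_\perp)\quad(0<i<n),\\
u_n^-&=(0,(\kappa_n\nn_n)_\perp), & u_n^+&=u_n^-+\xi_ne_1.
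\end{align*}

Call $m\in M_\psi$ a \emph{candidate} for the $i$-th leg if $m\ne0$ and, when $0<i<n$, also $m\ne m_i$. We claim that for almost every limit point, no $p(g_im_i)$ lies on the boundary of $(0,\infty)\times\BB$, and no candidate has $p(g_im)\in\partial\mathcal C_i$.

For $m\ne0$, the analytic map $g\mapsto p(gm)$ is nonzero a.e.\ on $H$. By the left $F$-invariance of Haar measure, it pulls back null sets of $\R^d$ to null sets of $H$. Applied to $m_i$, $m$ and $m-m_i$, this takes care of the first assertion and of the flat ends of the cylinders, except for the ends at $u_0^-$ and $u_n^+$. Those two are dealt with by varying $\xi_0$.

For the lateral boundary of $\mathcal C_i$, fix all variables except $\kappa_{i-1}$ (or except $\kappa_1$, if $i=0$). Then $(\kappa_i\nn_i)_\perp$ (respectively $(\kappa_0\nn_1)_\perp$) has an absolutely continuous distribution. Hence so does the center of each cross section of $\mathcal C_i$ strictly between the ends. This proves the claim.

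At such a limit point, for small $r$, a candidate gives a site obstructing the $i$-th leg precisely when $p(g_im)\in\mathcal C_i$. To the site $y_i$ we attach the element
$$(0,m_1,\dots,m_{i-1},0,\dots,0)\in(\Z^N)^{n+1}.$$
To an obstructing candidate $m$ we attach $(m,0,\dots,0)$ if $i=0$, and $(0,m_1,\dots,m_{i-1},m,0,\dots,0)$ if $i\ge1$. These elements are all distinct. The one with entries $(m'_0,\dots,m'_n)$ corresponds to the site $y+h$, where
$$h=\sum_{l=0}^np(\gamma_lm'_l).$$
Thus $\chi$ is a product of factors $\one_Y(y+h)$ and $1-\one_Y(y+h)$, indexed by a set which does not depend on $r$. There is at least one factor of the first kind.

\medskip
\noindent\textbf{Step 4: Conclusion.}
Since $(\gamma_lm'_l)^*=(g_lm'_l)^*$, the vectors $h$ belong to $\Delta_C$, with $C$ depending only on $n$, $\psi$ and $M_\psi$. By \eqref{eq: theta on orbit} and the continuity of $\theta$,
$$\iota(h)\to\sum_{l=0}^n\theta(g_l,\gamma_l,m'_l).$$
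Only finitely many index sets can occur. So by Theorem \ref{thm: ae ergodic}, the limiting tuple is ergodic for almost every limit point. By Proposition \ref{prop: correlations}, the quantity $R^{-d}\sum_y\widetilde G\chi$ then converges, to a value which depends on the limit point but not on the sequence or on $x$.

We have shown that the integrands in \eqref{eq: main formula} are uniformly bounded, and converge along every sequence tending to almost any given point. By \eqref{eq: vague}, the finite measures $d\xi_0\prod_i\psi(g_i)\,d\nu_r$ converge weakly. The extended continuous mapping theorem now shows that $I_r(\psi)$ converges, to a limit independent of $x$. \qed

\subsection{Proof of Corollary \ref{cor: free path}}
Apply the preceding argument to $I'_r$ with $n=1$, and let $G$ and $\bar\psi$ increase to one, as Lemma \ref{lem: tight} allows. The measure $\sigma(v_0,v_1)\,dv_1$ becomes Lebesgue measure in $w=(\kappa_0\nn_1)_\perp\in\BB$, and $\mathcal C_0=[-\xi_0,0]\times(w+\BB)$. The limiting frequency of $\chi$ depends only on $(\xi_0,w,g_0,\gamma_0)$. So $\rho$ enters only through its integral, which proves the first assertion.

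For the Thue--Morse tiling we may take $M=\Z^d$, so that $H=\SL_d(\R)$ and $\Gamma=\SL_d(\Z)$. The exchange of the two colors commutes with translations, and therefore acts on $Z$ as translation by some $z_0$. It also commutes with $\omega$, so $\Phi z_0=z_0$. As $\Phi$ is multiplication by $2$, we get $z_0=0$.

Hence in \eqref{eq: Psi} we have $\mathbb E(f|Z)=f_0/2$, where $f_0$ is the sum of $b$ over the centers of all the cubes. The function $f_0$ is defined on the quotient $\R^d/\Z^d$ of $Z$, and by \eqref{eq: theta} the map $\theta$ projects to zero in this quotient. So for the tuples which occur,
$$\Psi(t)=2^{-k}\int b^k=2^{-k}.$$
It follows that the frequency with which one site is occupied and $j$ obstructing sites are vacant is $2^{-1-j}$. This gives \eqref{eq: TM}. \qed

\end{document}
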